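\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmALPH}{Theorem}
\renewcommand{\thethmALPH}{\Alph{thmALPH}}
\newtheorem{corALPH}[thmALPH]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\dist}{\mathbf d}
\newcommand{\Rad}{\mathsf R}
\newcommand{\psf}{\mathsf p}
\newcommand{\Ssf}{\mathsf S}
\newcommand{\Bsf}{\mathsf B}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ocal}{\mathcal O}
\DeclareMathOperator{\sn}{sn}
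\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\inr}{inr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Jac}{Jac}

\title[Reverse isoperimetric comparison]{The sharp reverse isoperimetric inequality for $\lambda$-convex manifolds and Alexandrov spaces with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp reverse isoperimetric comparison theorem in every dimension. A compact Riemannian manifold, or Alexandrov space, with curvature $\geq c$ and $\lambda$-convex boundary has at most the boundary area of the $\lambda$-convex lens of equal volume in the model space of curvature $c$, and equality characterises the lens. This was known in dimension two, and for bodies in spaces of constant curvature. Consequences include:
\begin{itemize}
\item optimal lower bounds for the volume and the inradius in terms of the boundary area alone,
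\item an explicit sharp inequality in nonnegative curvature,
\item Gromov--Hausdorff and topological stability of the lens.
\end{itemize}
No assumption is made on the topology, on the injectivity radius, or on upper curvature bounds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compact Riemannian manifold with boundary is \emph{$\lambda$-convex}, where $\lambda>0$, if all principal curvatures of its boundary are at least $\lambda$. In the presence of a lower bound for the sectional curvature, this condition limits the size of a domain from above. The radial angle comparison of Borisenko and Drach \cite{BD13,Dra24} and Drach's rolling theorem \cite{Dra24} make this precise, and Boldt, G\"uneysu and Pigola \cite[Section~4]{BGP25} use both in their study of the normal injectivity radius and of bounded geometry. The present paper gives the sharp bound in the opposite direction: we determine how little volume a $\lambda$-convex boundary of given area can enclose.

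Let $\mathbb M^n(c)$ be the simply connected space of constant curvature $c$. A \emph{$\lambda$-convex lens} is a compact intersection of two convex regions of $\mathbb M^n(c)$ bounded by totally umbilical hypersurfaces of curvature $\lambda$. In $\R^n$ it is the intersection of two balls of radius $1/\lambda$, which are allowed to coincide. The notion of $\lambda$-convexity extends to Alexandrov spaces, see Definition~\ref{def:convex}, and we work in that generality.

\begin{thmALPH}[Reverse isoperimetric comparison, Theorem~\ref{thm:main}]\label{A}
Let $n\geq2$, $c\in\R$ and $\lambda>0$. Let $X$ be a compact $n$-dimensional Alexandrov space with curvature $\geq c$ and nonempty $\lambda$-convex boundary, for instance a compact connected Riemannian manifold with boundary such that
\begin{itemize}
\item all sectional curvatures are $\geq c$,
\item all principal curvatures of the boundary are $\geq\lambda$.
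\end{itemize}
Then there is a $\lambda$-convex lens $L\subseteq\mathbb M^n(c)$ with $|L|=|X|$, and
\[
|\partial X|\leq|\partial L|\,.
\]
Equality holds if and only if $X$ is isometric to $L$.
\end{thmALPH}

For bodies $X\subseteq\mathbb M^n(c)$ this statement was conjectured by Borisenko. It was proved in $\R^2$ in \cite{BD14,FKV16}, in $\R^3$ by Drach and Tatarko \cite{DT23}, in the other three-dimensional model spaces by Drach, Solanes and Tatarko \cite{DST26}, and recently in all model spaces by Drach and Tatarko \cite{DT26}. For variable curvature, the only case known to us is Borisenko's theorem on two-dimensional Alexandrov spaces \cite{Bor17}. The papers \cite{Bor17} and \cite{DT26} are thus the closest predecessors of Theorem~\ref{A}. Our proof uses neither. The theorem is related to \cite{DT26} as the L\'evy--Gromov inequality is to the isoperimetric inequality on the sphere. Note that it applies, with suitable $c$ and $\lambda$, to every compact manifold with strictly convex boundary. Such a manifold has no description as an intersection of balls, and its topology is arbitrary.

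We deduce Theorem~\ref{A} from a family of linear inequalities which also involve the inradius $\inr(X)=\max\dist(\cdot,\partial X)$. The lenses other than the ball form a family $L_\rho$, $0<\rho<\rho_*$, parametrised by their inradius. Put $A(\rho)=|\partial L_\rho|$ and $V(\rho)=|L_\rho|$.

\begin{thmALPH}[Theorem~\ref{thm:linear}]\label{B}
There is an explicit continuous function $\mu$ on $(0,\rho_*)$ with $\mu>A'/V'$ such that, for every $X$ as in Theorem~\ref{A} and every $\rho\in(0,\rho_*)$ with $\rho<\inr(X)$,
\[
|\partial X|-A(\rho)\leq\mu(\rho)\big(|X|-V(\rho)\big)\,.
\]
\end{thmALPH}

To describe the proof, let $X$ be smooth and $c=0$. Fix an origin $o$, let $u=\dist(o,\cdot)^2/2$, and let $h$ be the outer normal derivative of $u$ on $\Sigma=\partial X$. The function $p=h-\lambda u$ is constant on a lens centred at $o$, and the radial angle comparison is a lower bound for it. The two curvature hypotheses give $\Hess^\Sigma u\leq1-\lambda h$. This bounds the divergence of a field $\varphi(u,p)\nabla^\Sigma u$ from above, provided its length increases with $|\nabla^\Sigma u|$. In Section~\ref{sec:calibration} we construct a function $\varphi$ with this monotonicity for which the resulting integral inequality is an equality on the lens. It bounds $|\Sigma|$ by the flux of a radial field, which the Laplacian comparison controls by $|X|$. The cut locus and the singularities of $X$ prevent a direct use of the divergence theorem. In Section~\ref{sec:flow} we replace it by the surjectivity of the gradient flow of $u$ on $\Sigma$. The idea of combining gradient flows with a homological surjectivity argument comes from Petrunin's bound for the boundary area in curvature $\geq1$ \cite[Section~3.3]{Pet07}.

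Our first application is a closed formula in nonnegative curvature. Here $\Bsf^n$ and $\Ssf^{n-1}$ are the Euclidean unit ball and sphere.

\begin{corALPH}[Corollary~\ref{cor:power}]
If $X$ has curvature $\geq0$ and $1$-convex boundary, then
\[
\frac{|X|}{|\Bsf^n|}\geq\left(\frac{|\partial X|}{|\Ssf^{n-1}|}\right)^{\frac{n+1}{n-1}},
\]
with equality only for $\Bsf^n$. The exponent is optimal.
\end{corALPH}

Part (i) of the second application extends the inradius estimates of \cite{Dra18} for two-dimensional Alexandrov spaces and of \cite{DT23} for model spaces.

\begin{corALPH}[Corollaries~\ref{cor:inradius} and \ref{cor:stability}]
Let $X$ be as in Theorem~\ref{A} and let $L\subseteq\mathbb M^n(c)$ be a $\lambda$-convex lens.
\begin{enumerate}[(i)]
\item If $|\partial X|=|\partial L|$, then $|X|\geq|L|$ and $\inr(X)\geq\inr(L)$.
\item If $|X|$ and $|\partial X|$ are sufficiently close to $|L|$ and $|\partial L|$, then $X$ is Gromov--Hausdorff close to $L$ and homeomorphic to a closed ball.
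\end{enumerate}
\end{corALPH}

\noindent
\emph{Notation and conventions}: We fix $n\geq2$, $c\in\R$, $\lambda>0$ and put
\[
m\coloneqq n-1\,,\qquad\kappa\coloneqq c+\lambda^2\,,\qquad\omega\coloneqq|\Ssf^m|\,.
\]
Volumes and areas are the Hausdorff measures $\Hcal^n$ and $\Hcal^m$. Geodesics are shortest paths of unit speed. The function $\sn$ solves $\sn''+c\sn=0$, $\sn(0)=0$, $\sn'(0)=1$. We set $\cs=\sn'$, $\md(r)=\int_0^r\sn$ and $v(r)=\int_0^r\sn^m$. Thus $\cs=1-c\md$ and $\sn^2=2\md-c\md^2$. Finally, $\pi_c=\pi/\sqrt c$ if $c>0$ and $\pi_c=\infty$ otherwise. General references on Alexandrov spaces are \cite{BuGP92,Pet07}.

\section{\texorpdfstring{$\lambda$}{Lambda}-convex spaces and lenses}

The function $\psf\coloneqq\sn-\lambda\md$ satisfies
\[
\psf''+c\,\psf+\lambda=0\,,\qquad(\psf')^2=1-2\lambda\psf-c\,\psf^2\,.
\]
Let $\Rad\in(0,\infty]$ be the first positive zero of $\psf'$. It is finite exactly if $\kappa>0$, and it is then the radius of a sphere of curvature $\lambda$ in $\mathbb M^n(c)$.

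\begin{definition}\label{def:convex}
Let $X$ be a compact $n$-dimensional Alexandrov space with curvature $\geq c$ and boundary $\Sigma\neq\emptyset$, and let $\delta\coloneqq\dist(\cdot,\Sigma)$. We call $X$ and $\Sigma$ \emph{$\lambda$-convex} if $\delta\leq\Rad$ and if $P\coloneqq\psf\circ\delta$ satisfies
\begin{equation}\label{eq:concave}
(P\circ\gamma)''+c\,P\circ\gamma+\lambda\leq0
\end{equation}
in the sense of distributions along every geodesic $\gamma$.
\end{definition}

This is the concavity which Alexander and Bishop \cite{AB10} derive from a lower bound on the extrinsic curvature of $\Sigma$ in the base-angle sense. We verify it in the two classical cases.

\begin{lemma}\label{lem:examples}
The following spaces satisfy Definition~\ref{def:convex}:
\begin{enumerate}[(i)]
\item compact connected Riemannian manifolds with sectional curvature $\geq c$ and nonempty boundary with principal curvatures $\geq\lambda$,
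\item convex bodies in $\mathbb M^n(c)$ which are intersections of convex regions bounded by totally umbilical hypersurfaces of curvature $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Since the boundary is strictly convex, $(X,g)$ is an Alexandrov space of curvature $\geq c$, and geodesics meet $\Sigma$ at most in their endpoints. Focal point comparison gives $\delta\leq\Rad$. Let $x$ be an interior point, $y\in\Sigma$ a nearest point and $0<\tilde\lambda<\lambda$. In an extension of $X$, take a small hypersurface $\tilde\Sigma$ tangent to $\Sigma$ at $y$, with second fundamental form $\tilde\lambda g$ at $y$. It meets $X$ only in $y$. Comparing index forms shows that $\tilde\Sigma$ has no focal point on the closed segment from $y$ to $x$. The normal exponential map of $\tilde\Sigma$ therefore defines a smooth distance function $\tilde\delta\geq\delta$ near $x$, with equality at $x$. By Riccati comparison, at $x$,
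\[
\Hess\tilde\delta\leq-\frac{\tilde\lambda\cs\tilde\delta+c\sn\tilde\delta}{\cs\tilde\delta-\tilde\lambda\sn\tilde\delta}\,\big(g-\dd\tilde\delta^2\big)\,.
\]
This yields \eqref{eq:concave} for $\tilde\lambda$ in the barrier sense, hence distributionally. Let $\tilde\lambda\to\lambda$.

(ii) For a single region, \eqref{eq:concave} is an equality. The function $P$ of an intersection is the infimum of the functions of its members.
\end{proof}

From now on, $X$ is $\lambda$-convex. Integration of \eqref{eq:concave} gives
\begin{equation}\label{eq:sturm}
0\leq P(\gamma(r))\leq P(\gamma(0))\cs r+(P\circ\gamma)'(0^+)\sn r-\lambda\md r
\end{equation}
for $0\leq r\leq\pi_c$ in the domain of $\gamma$. If $c>0$, the right-hand side is negative at $r=\pi_c$. Hence $\operatorname{diam}X<\pi_c$.

Let $\rho_*$ be the supremum of all $\rho<\Rad$ with $\lambda+c\,\psf(\rho)>0$. For $0<\rho<\rho_*$, the \emph{lens} $L_\rho$ is the intersection of the two regions as in Lemma~\ref{lem:examples}(ii) which contain a given ball of radius $\rho$ and touch it at the ends of a diameter. Use polar coordinates about its centre, and let $\vartheta\in[0,\pi/2]$ be the angle to this diameter. Since \eqref{eq:concave} is an equality for each region, $L_\rho=\{r\leq r_\rho(\vartheta)\}$, where $r=r_\rho(\vartheta)$ is the first positive solution of
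\begin{equation}\label{eq:lens}
\psf(\rho)\cs r-\psf'(\rho)\cos\vartheta\,\sn r-\lambda\md r=0\,.
\end{equation}
The function $r_\rho$ is strictly increasing. We put $A(\rho)\coloneqq|\partial L_\rho|$ and $V(\rho)\coloneqq|L_\rho|$, so that $A(0^+)=V(0^+)=0$.

If $\kappa>0$, then $\rho_*=\Rad$, and we add the ball $L_\Rad$, with $r_\Rad\equiv\Rad$, to the family. If $\kappa\leq0$, then $V(\rho)\to\infty$ as $\rho\to\rho_*$. Indeed, $\rho_*=\infty$ if $\kappa=0$, and for $\kappa<0$ the lenses exhaust the $\rho_*$-neighbourhood of a totally geodesic hyperplane.

\section{A calibration for the lens}\label{sec:calibration}

This section concerns functions of two real variables only. Fix $\rho\in(0,\rho_*)$ and put
\[
p_0\coloneqq\psf(\rho)>0\,,\qquad u_*\coloneqq\frac{p_0}{\lambda+cp_0}\,.
\]
The variables are $u=\md r$, with $0<r<\pi_c$, and $p\geq p_0$. We regard $\sn$, $\cs=1-cu$, $v$ and $S\coloneqq\sn^2=2u-cu^2$ as functions of $u$. For functions of $(u,p)$, a prime denotes $\partial_u$. Define the polynomials
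\begin{equation}\label{eq:defs}
\begin{gathered}
h\coloneqq p+\lambda u\,,\qquad t^2\coloneqq S-h^2\,,\qquad q\coloneqq\cs-\lambda h\,,\\
\ell\coloneqq h\cs-\lambda S\,,\qquad\beta\coloneqq qh+\ell\,,\qquad s^2\coloneqq1-2\lambda p-cp^2\,.
\end{gathered}
\end{equation}
We write $t$ and $s$ for the nonnegative roots where these exist. Substitution gives
\begin{equation}\label{eq:ids}
\begin{gathered}
(t^2)'=2q\,,\qquad\beta'=-2\kappa h\,,\qquad\ell=qh-\lambda t^2=p-(\lambda+cp)u\,,\\
s^2=q^2+\kappa t^2\,,\qquad s^2S=t^2+\ell^2\,,\qquad s^2h=q\ell+(\lambda+cp)t^2\,,\\
Sq=t^2\cs+\ell h\,,\qquad h=(\lambda+cp)S+\ell\cs\,.
\end{gathered}
\end{equation}

Suppose $u\leq u_*$. Then $\cs>0$ and
\begin{equation}\label{eq:ell}
\ell=(p-p_0)\cs+(\lambda+cp_0)(u_*-u)\geq0\,.
\end{equation}
Equality holds only at $(u_*,p_0)$, where $t^2=s^2S>0$. Consequently $qh=\ell+\lambda t^2>0$ wherever $t^2\geq0$. For fixed $p$, the set $\{u\leq u_*\mid t^2>0\}$ is therefore empty or an interval $(u_0,u_*]$ on which $t$ increases from $0$. In the second case $s=q(u_0,p)>0$, and we define $\vartheta\in[0,\pi/2]$ on $[u_0,u_*]$ by
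\[
t=s\sn\sin\vartheta\,,\qquad\ell=s\sn\cos\vartheta\,.
\]
By \eqref{eq:ids} we have $(\ell/\sn)'=-h/\sn^3<0$. Hence $u$ is a smooth function of $(\vartheta,p)$, also at $\vartheta=0$, and
\begin{equation}\label{eq:theta}
\vartheta'=\frac h{tS}\,,\qquad\partial_p\vartheta=-\frac q{s^2t}\,.
\end{equation}
For $p=p_0$ the equation $\ell=s\sn\cos\vartheta$ is \eqref{eq:lens}, so that $u=\md r_\rho(\vartheta)$, and $u_*$ corresponds to the edge of the lens. By \eqref{eq:theta}, the area element of this radial graph is $\sn^m\sqrt{1+t^2/h^2}$, which equals
\[
a\coloneqq\sn^n/h\,.
\]
Thus $A(\rho)/\omega$ and $V(\rho)/\omega$ are the means of $a(\cdot,p_0)$ and $v$ with respect to $\sin^{m-1}\vartheta\,\dd\vartheta$ on $[0,\pi/2]$.

For all $(u,p)$ we have $v'=\sn^{m-1}$ and $a'=Hv'$, where
\[
H\coloneqq\frac{m\cs}h+\frac\ell{h^2}\,.
\]
Since $h^2(\lambda H+mc)=m(\lambda+cp)h+\lambda\ell$, the derivative of $H$ can be written in two ways:
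\begin{equation}\label{eq:H}
-h^3H'=(\lambda+cp)(nh-2\lambda u)+2\lambda p=\frac nm\,h^2(\lambda H+mc)+\frac{m-1}m\,\lambda\ell\,.
\end{equation}
With $a_*\coloneqq a(u_*,p_0)$ and $v_*$ the value of $v$ at $u_*$, we define
\begin{equation}\label{eq:mu}
\mu=\mu(\rho)\coloneqq\frac{\omega a_*-A(\rho)}{\omega v_*-V(\rho)}\,,\qquad C\coloneqq a_*-\mu v_*\,,
\end{equation}
so that
\begin{equation}\label{eq:balance}
A(\rho)=\mu V(\rho)+C\omega\,.
\end{equation}
Finally, let
\[
f\coloneqq a-\mu v-C\,,\qquad z\coloneqq\frac{\mu v+C}{\sn^n}\,,\qquad w\coloneqq\frac fa=1-zh\,.
\]

\begin{lemma}\label{lem:signs}
One has $\mu>H(u_*,p_0)>0$ and $C>0$. There is $\bar p\in(p_0,\infty)$ such that $\{u\mid w(u,p)>0\}$ is empty for $p\geq\bar p$, and is an interval $(u_1,u_2)$ with $0<u_1<u_2\leq u_*$ for $p_0\leq p<\bar p$. In the latter case $u_1$ and $u_2$ depend smoothly on $p$, $u_2(p_0)=u_*$, and
\[
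H>\mu\ \text{ on }(0,u_1]\,,\qquad H(u_2,p)<\mu\,.
\]
\end{lemma}
\begin{proof}
By the first formula in \eqref{eq:H}, $f(\cdot,p_0)$ is a strictly concave function of $v$ on its whole domain. It vanishes at $u_*$ and has mean zero on the lens by \eqref{eq:balance}. So it has a second zero $u_1(p_0)<u_*$, and it is negative outside $[u_1(p_0),u_*]$. In particular $-C=f(0^+,p_0)<0$ and $\mu>H(u_*,p_0)$. At $(u_*,p_0)$ we have $\ell=0$, whence $H=m\cs^2/(\lambda S)>0$ and $\lambda H+mc=m/S$. It follows that $\lambda\mu+mc>0$.

As $\partial_pw=-z<0$, the sets $\{u\mid w(u,p)>0\}$ decrease with $p$, lie in $[u_1(p_0),u_*]$, and are nonempty exactly on a bounded interval $[p_0,\bar p)$. By \eqref{eq:ell} and the second formula in \eqref{eq:H}, $H'<0$ at every zero of $H-\mu$ in $(0,u_*]$. So $f'=(H-\mu)v'$ has at most one zero there, at which it passes from positive to negative values. Since $f(0^+,p)<0$ and $f(u_*,p)\leq0$, the remaining claims follow, smoothness by the implicit function theorem.
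\end{proof}

Let $\tilde\partial_p$ denote the derivative in $p$ at fixed $\vartheta$, and put
\[
T\coloneqq t^m\Big(\frac\mu m-\frac{\cs}h\Big)\,.
\]
By \eqref{eq:theta} we have $\tilde\partial_pu=qS/(s^2h)$. Together with \eqref{eq:ids} this gives
\[
\tilde\partial_pf=-\frac a{s^2}\Big((\mu-H)q+\frac{s^2}h\Big)\,,\qquad T'=t^{m-2}\Big((\mu-H)q+\frac{s^2}h\Big)\,.
\]
For fixed $p$ we also have $a\sin^{m-1}\vartheta\,\dd\vartheta=s^{1-m}t^{m-2}\dd u$. Therefore
\begin{equation}\label{eq:exact}
f\sin^{m-1}\vartheta\,\dd\vartheta=s^{1-m}\,wt^{m-2}\,\dd u\,,\qquad
\tilde\partial_pf\,\sin^{m-1}\vartheta\,\dd\vartheta=-s^{-n}\,T'\,\dd u\,.
\end{equation}
These identities hold for arbitrary constants $\mu$ and $C$. Integrate the second one over $[0,\pi/2]$ at $p=p_0$ and compare the coefficients of $\mu$. For the derivatives of $A$ and $V$ in $\rho$ we obtain
\begin{equation}\label{eq:slope}
V'(\rho)>0\,,\qquad 0<A'(\rho)=H(u_*,p_0)\,V'(\rho)<\mu(\rho)\,V'(\rho)\,.
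\end{equation}

We come to the main result of this section. Below, $\varphi'_+$ is the right derivative in $u$.

\begin{proposition}[Calibration]\label{prop:calibration}
There is a function $\varphi\geq0$ on $\{p>p_0\}$ with the following properties:
\begin{enumerate}[(i)]
\item for each $p_1>p_0$, its restriction to $\{p\geq p_1\}$ is Lipschitz and has compact support in $\{t^2>0\}$,
\item $t^2\varphi'_++mq\varphi\leq-w$,
\item on $\{t^2\geq0\}$, the function $t\varphi$ is nonincreasing in $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: construction.} Let $I\subseteq[p_0,\bar p)$ be the maximal interval containing $p_0$ on which $t^2(u_2,p)>0$. For $p\in I$ and $u_0\leq u\leq u_2$ define
\[
F(u,p)\coloneqq\int_u^{u_2}wt^{m-2}\,\dd u=s^{m-1}\int_{\vartheta(u,p)}^{\vartheta(u_2,p)}f\sin^{m-1}\vartheta\,\dd\vartheta\,,
\]
and let $J(p)\coloneqq s^{1-m}F(u_0,p)$. Then $J(p_0)=0$ by \eqref{eq:balance}. At $u_2$ we have $\mu>H\geq m\cs/h$, that is,
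\begin{equation}\label{eq:Tpos}
T(u_2,p)>0\,.
\end{equation}
As $f(u_2,p)=0$, \eqref{eq:exact} gives $\dd J/\dd p=-s^{-n}T(u_2,p)<0$. Thus $J\leq0$ on $I$, which forces $u_0<u_1$. If $I$ ended before $\bar p$, then at its endpoint $t^2(u_1,p)\geq0$ by continuity, and hence $t^2(u_2,p)>0$, contradicting maximality. So $I=[p_0,\bar p)$.

Let $p_0<p<\bar p$. Then $F(u_0,p)<0$, $F$ increases strictly on $[u_0,u_1]$, and $F$ decreases strictly to zero on $[u_1,u_2]$. So $F>0$ exactly on an interval $(u_-,u_2)$ with $u_0<u_-<u_1$. Put
\[
\Ocal\coloneqq\{p_0<p<\bar p,\ u_-<u<u_2\}\,,\qquad
\varphi\coloneqq\begin{cases}F/t^m&\text{on }\Ocal\,,\\0&\text{elsewhere}\,.\end{cases}
\]

\emph{Step 2: proof of (i) and (ii).} We may assume $p_1<\bar p$. On $\Ocal\cap\{p\geq p_1\}$, the inequality $F>0$ implies $\int_0^\vartheta|f|\,\dd\vartheta\geq|J(p_1)|$. Since $f$ is bounded there, $\vartheta$ is bounded away from zero. So is $\ell$ by \eqref{eq:ell}, and hence so is $t=\ell\tan\vartheta$. We have $\partial_pF=\int_u^{u_2}\partial_p(wt^{m-2})\,\dd u$, so the first derivatives of $\varphi$ are bounded on this set. Moreover, $\varphi$ tends to zero as $u\to u_-$, $u\to u_2$ or $p\to\bar p$. This proves (i).

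For $u_-\leq u<u_2$, (ii) is the equation $F'=-wt^{m-2}$. At all other points $\varphi=\varphi'_+=0$ and $w\leq0$.

\emph{Step 3: a formula for $\partial_p(t\varphi)$.} Let $\chi\coloneqq t\varphi$. For (iii) it suffices to prove $\partial_p\chi\leq0$ on $\Ocal$. We abbreviate
\[
\mu_1\coloneqq\mu-m\lambda\,,\qquad b\coloneqq(m-1)\varphi\,,\qquad j\coloneqq zS-h=zt^2-hw\,.
\]
By \eqref{eq:ids}, $\partial_p\log(s/t)=q\ell/(s^2t^2)$. Differentiate $\chi=(s/t)^{m-1}\int f\sin^{m-1}\vartheta\,\dd\vartheta$ using \eqref{eq:theta} and \eqref{eq:exact}. The result is
\begin{equation}\label{eq:chi}
s^2t^{m-1}\partial_p\chi=Q-T(u_2,p)\,,
\end{equation}
where
\begin{equation}\label{eq:Q}
Q\coloneqq T+\frac{wSq}h\,t^{m-2}+(m-1)\frac{q\ell F}{t^2}=t^{m-2}\Big(\frac{\mu_1}m\,t^2-qj+q\ell b\Big)\,.
\end{equation}
The last equality uses $Sq=t^2\cs+\ell h$ and $\ell=qh-\lambda t^2$. Fix $p$. Since $Q(u_2)=T(u_2)$, we have to show that $Q\leq Q(u_2)$ on $[u_-,u_2]$.

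We also have $t^{m-1}\partial_p\chi=\partial_pF+(m-1)hF/t^2$. Differentiating this in $u$, with $\partial_pt=-h/t$ and $(h/t^2)'=-\beta/t^4$, gives
\begin{equation}\label{eq:Qprime}
Q'=s^2t^{m-4}N\,,\qquad N\coloneqq j-\beta b\,.
\end{equation}

\emph{Step 4: a maximum principle.} Suppose that the maximum of $Q$ on $[u_-,u_2]$ exceeds $Q(u_2)$. It is then positive by \eqref{eq:Tpos}. At $u_-$ we have $b=0$ and $w<0$, so $N=j>0$. The maximum is therefore attained at an interior point, at which
\begin{equation}\label{eq:max}
Q>0\,,\qquad j=\beta b\,,\qquad N'\leq0\,.
\end{equation}
The definitions of $z$ and $F$ give
\[
j'=\mu-\lambda-(m-1)z\cs\,,\qquad t^2b'=-(m-1)w-mqb\,.
\]
From \eqref{eq:ids} we get $z(t^2\cs+\beta h)=zq(S+h^2)=q(2j+2h-zt^2)$. Using also $\beta=2qh-\lambda t^2$ and $\beta'=-2\kappa h$, we find
\[
t^2N'=\mu_1t^2+(m-1)qzt^2-2(m-1)qj+mq\beta b+2\kappa ht^2b\,.
\]
At our point $j=\beta b$, so \eqref{eq:Q} reads
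\begin{equation}\label{eq:Qcrit}
mt^{2-m}Q=\mu_1t^2-mq^2hb\,.
\end{equation}
Eliminating $\mu_1$ and using $s^2=q^2+\kappa t^2$, we arrive at
\begin{equation}\label{eq:key}
t^2N'=mt^{2-m}Q+2s^2hb+q\big((m-1)zt^2-(m-2)\ell b\big)\,.
\end{equation}
We claim that the last bracket is nonnegative. This is clear for $m\leq2$. Let $m\geq3$, and recall that $0\leq\ell\leq qh\leq\beta$.

If $w\geq0$, then $\ell b\leq\beta b=j\leq zt^2$, which suffices.

If $w<0$, then $z>1/h$ and $u<u_1$. Lemma~\ref{lem:signs} yields
\[
\mu_1<H-m\lambda=\frac{mq}h+\frac\ell{h^2}\leq(m+1)\frac qh<(m+1)qz\,.
\]
Now \eqref{eq:Qcrit} and $Q>0$ give $\ell b\leq qhb<\frac{m+1}m\,zt^2$. This suffices because $(m-2)(m+1)\leq m(m-1)$.

The claim and \eqref{eq:key} imply $N'>0$, contradicting \eqref{eq:max}.
\end{proof}

\section{Radial angle comparison and the gradient flow on the boundary}\label{sec:flow}

We keep $\rho$ and the objects of Section~\ref{sec:calibration}, and assume that $\rho<\inr(X)$. Choose $o\in X$ with $\delta(o)>\rho$, so that $P(o)>p_0$. Let $r\coloneqq\dist(o,\cdot)$ and $u\coloneqq\md\circ\,r$. The curvature bound says that
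\begin{equation}\label{eq:toponogov}
(u\circ\gamma)''\leq1-c\,u\circ\gamma
\end{equation}
along geodesics. We call $x\in\Sigma$ \emph{regular} if the tangent cone $T_xX$ is a Euclidean half-space.

\begin{remark}\label{rem:facts}
We use the following known facts.
\begin{enumerate}[(i)]
\item The double of $X$ is an Alexandrov space of curvature $\geq c$ without boundary \cite{Per91}. Almost every point of $\Sigma$ is regular. At a regular point $x$, the blow-ups of $\Sigma$ converge to $\partial T_xX$, and a neighbourhood of $x$ in $\Sigma$ is bi-Lipschitz to an open subset of $\R^m$. For each $\eta>0$, some neighbourhood of $x$ in the double is $(1+\eta)$-bi-Lipschitz to an open subset of $\R^n$. See \cite[\S\S9, 10, 12]{BuGP92} and \cite{Fuj22}.

\item There is a unique vector $\nabla_xu\in T_xX$ with $\dd_xu\leq\langle\nabla_xu,\cdot\rangle$ and $\dd_xu(\nabla_xu)=|\nabla_xu|^2$, and its norm is lower semicontinuous in $x$. The gradient flow $(\Phi_\tau)_{\tau\geq0}$ is a continuous semigroup of $e^{K\tau}$-Lipschitz maps, for some $K$, and it preserves $\Sigma$. Its curves have right derivative $\nabla u$ at all times. See \cite[Sections~1, 2, 4]{Pet07}. In particular, $|\nabla u|$ is right-continuous along these curves.

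\item The boundary of the $\Z_2$-fundamental class of $(X,\Sigma)$ is a class in $H_m(\Sigma;\Z_2)$ with nonzero image in $H_m(\Sigma,\Sigma\setminus\{x\};\Z_2)$ for each regular $x$, see \cite{Mit16}. So the image of a map $\Sigma\to\Sigma$ homotopic to the identity contains all regular points.

\item For Lipschitz functions $\zeta\geq0$ vanishing on $\Sigma\cup\{o\}$, the Laplacian comparison \cite{KS07} gives $-\int_X\langle\nabla r,\nabla\zeta\rangle\leq m\int_X\zeta\cs r/\sn r$.

\item Let $\psi$ be a Lipschitz map from an open subset of $\R^m$ to a metric space. At almost every $\bar x$ there is a seminorm, the metric differential, with
\[
\dist(\psi(y),\psi(y'))=\|y-y'\|+o(|y-\bar x|+|y'-\bar x|)\,.
\]
The area formula holds with Jacobian $|\Bsf^m|/|\{\|\cdot\|\leq1\}|$. See \cite{Kir94}.
\end{enumerate}
\end{remark}

On $\Sigma$ we define
\[
t\coloneqq|\nabla u|\leq\sn r\,,\qquad h\coloneqq\sqrt{\sn^2r-t^2}\,,\qquad p\coloneqq h-\lambda u\,,\qquad q\coloneqq\cs r-\lambda h\,,
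\]
in agreement with \eqref{eq:defs}. For $y\in X\setminus\{o\}$, let $k(y)$ be the infimum of $(P\circ\gamma)'(0^+)$ over the geodesics $\gamma$ from $y$ to $o$. On a smooth boundary this is the cosine of the radial angle. By \eqref{eq:sturm},
\[
(P\circ\gamma)'(0^+)=\sup_{\sigma>0}\frac{P(\gamma(\sigma))-P(\gamma(0))\cs\sigma+\lambda\md\sigma}{\sn\sigma}\,.
\]
Since limits of geodesics are geodesics, $k$ is lower semicontinuous. Taking $\sigma=r$, we obtain a form of the radial angle comparison of \cite{BD13,Dra24}:
\begin{equation}\label{eq:angle}
k\sn r\geq P(o)+\lambda u>0\qquad\text{on }\Sigma\,.
\end{equation}

\begin{lemma}\label{lem:good}
There is a Borel set $\Sigma_0\subseteq\Sigma$ of full measure, consisting of regular points, such that at every $x\in\Sigma_0$ one has $h=k\sn r$, $p\geq P(o)$ and
\begin{equation}\label{eq:multiplier}
\langle\nabla_xu,\xi\rangle=\dd_xu(\xi)+h(x)\,\dd_xP(\xi)\qquad\text{for all }\xi\in T_xX\,.
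\end{equation}
\end{lemma}
\begin{proof}
Cover the regular points by countably many bi-Lipschitz parametrisations $\psi$ of open subsets of $\Sigma$. Almost every $x=\psi(\bar x)$ is regular and such that, at $\bar x$, $\psi$ is metrically differentiable and $u\circ\psi$ is differentiable. The blow-ups of $\psi$ at $\bar x$ subconverge to an isometric embedding of an $m$-dimensional normed space into $\partial T_xX=\R^m$ which fixes the origin. Such a map is a linear isomorphism. Hence $\dd_xu$ is linear on $\partial T_xX$.

By the first variation formula, $\dd_xu(\xi)=-\sn r\max_e\langle e,\xi\rangle$, where $e$ runs through the directions of the geodesics from $x$ to $o$. By linearity, all these $e$ have the same projection to $\partial T_xX$. As they are unit vectors in a half-space, they coincide. Let $\nu$ be the inner unit normal of $T_xX$. Then $\dd_xP=\langle\nu,\cdot\rangle$ and $k(x)=\langle e,\nu\rangle$. The vector $-\sn r\,(e-k\nu)\in\partial T_xX$ has the two properties which define $\nabla_xu$. This gives $h=k\sn r$ and \eqref{eq:multiplier}. Finally, $p\geq P(o)$ is \eqref{eq:angle}.
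\end{proof}

Through $(u,p)$, all functions of Section~\ref{sec:calibration} become functions on $\Sigma_0$.

\begin{lemma}\label{lem:flux}
One has $\int_\Sigma zh\,\dd\Hcal^m\leq\mu|X|+C\omega$. In particular, $|\Sigma|<\infty$.
\end{lemma}
\begin{proof}
The function $G(r)\coloneqq(\mu v+C)/\sn^m=z\sn$ satisfies $\dd G/\dd r+mG\cs/\sn=\mu$. For small $\varepsilon,\sigma>0$, apply Remark~\ref{rem:facts}(iv) to
\[
\zeta=G(r)\cdot\min\{P/\varepsilon,1\}\cdot\min\{v(r)/v(\sigma),1\}\,.
\]
Since $-\langle\nabla r,\nabla P\rangle=k$ almost everywhere in $X$, this gives
\[
\frac1\varepsilon\int_{\{P<\varepsilon\}}G(r)k\,\dd\Hcal^n\leq\mu|X|+(\mu v(\sigma)+C)\frac{|\Bsf_\sigma(o)|}{v(\sigma)}\,.
\]
By Bishop's inequality the last quotient is at most $\omega$. Letting $\sigma\to0$, we may replace the right-hand side by $\mu|X|+C\omega$.

For every open $U\subseteq X$ we have
\[
\liminf_{\varepsilon\to0}\varepsilon^{-1}\,|U\cap\{\delta<\varepsilon\}|\geq\Hcal^m(U\cap\Sigma)\,.
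\]
Indeed, by Remark~\ref{rem:facts}(i) we can exhaust $U\cap\Sigma$ in measure by finite disjoint unions of compact sets, each of which is a Lipschitz image of a compact subset of $\R^m$ and lies in a $(1+\eta)$-bi-Lipschitz chart of the double. For such sets in $\R^n$, the Minkowski content equals $\Hcal^m$ \cite[3.2.39]{Fed69}. It remains to let $\eta\to0$.

For small $\varepsilon$ we have $\{\delta<\varepsilon\}\subseteq\{P<\varepsilon\}$, and the lower semicontinuous function $G(r)k$ is positive on the latter set by \eqref{eq:angle}. Applying the last inequality to its superlevel sets gives $\int_\Sigma G(r)k\leq\mu|X|+C\omega$. On $\Sigma_0$ the integrand equals $zh$, which has a positive lower bound.
\end{proof}

If $X$ and $u|_\Sigma$ are smooth, the next proposition follows from the divergence theorem, because Proposition~\ref{prop:calibration} and $\Hess^\Sigma u\leq q$ imply $\operatorname{div}^\Sigma(\varphi\nabla^\Sigma u)\leq-w$. The proof below needs no second derivatives.

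\begin{proposition}\label{prop:flow}
One has $\int_\Sigma w\,\dd\Hcal^m\leq0$.
\end{proposition}
\begin{proof}
For small $\tau>0$ and $x\in\Sigma$ put
\[
\Lambda_\tau(x)\coloneqq\exp\int_0^\tau q(\Phi_\sigma x)\,\dd\sigma\,.
\]
Let $E_\tau$ be the Borel set of all $x\in\Sigma_0$ such that $\Phi_\sigma x\in\Sigma_0$ for $\sigma=\tau$ and for almost every $\sigma\in[0,\tau]$.

\emph{Step 1: $\Phi_\tau(E_\tau)$ has full measure in $\Sigma$.} The set
\[
\{(\sigma,y)\in[0,\tau]\times\Sigma\mid y\in\Phi_{\tau-\sigma}(\Sigma\setminus\Sigma_0)\}
\]
is analytic, and its section at each $\sigma$ is null, because the flow maps are Lipschitz. By Fubini's theorem, almost every $y\in\Sigma$ avoids the sections at $\sigma=0$, at $\sigma=\tau$ and at almost every other $\sigma$. Such a $y$ is regular. By Remark~\ref{rem:facts}(iii), $y=\Phi_\tau x$ for some $x\in\Sigma$, and then $x\in E_\tau$.

\emph{Step 2: a distance estimate.} Let $x,y\in\Sigma_0$ be at a small distance $l>0$, and let $\xi_x,\xi_y$ be the initial directions at the two ends of a geodesic joining them. Since $P(x)=P(y)=0$, the inequalities \eqref{eq:toponogov} and \eqref{eq:sturm} give
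\begin{gather*}
\dd_xu(\xi_x)+\dd_yu(\xi_y)\geq-\tfrac l2\big(\cs r(x)+\cs r(y)\big)-O(l^2)\,,\\
\dd_xP(\xi_x),\ \dd_yP(\xi_y)\geq\lambda\frac{\md l}{\sn l}=\frac{\lambda l}2+O(l^3)\,.
\end{gather*}
With \eqref{eq:multiplier} we obtain
\[
-\langle\nabla_xu,\xi_x\rangle-\langle\nabla_yu,\xi_y\rangle\leq\tfrac l2\big(q(x)+q(y)\big)+O(l^2)\,,
\]
uniformly in $x$ and $y$. The left-hand side bounds the upper right derivative of the distance between the gradient curves through $x$ and $y$. For nearby $x,y\in E_\tau$ this applies at almost all times, so that
\begin{equation}\label{eq:distance}
\dist(\Phi_\tau x,\Phi_\tau y)\leq\sqrt{\Lambda_\tau(x)\Lambda_\tau(y)}\;\dist(x,y)\,\big(1+O(\dist(x,y))\big)\,.
\end{equation}

\emph{Step 3: the Jacobian.} Let $\psi$ be a parametrisation as in Lemma~\ref{lem:good}. For almost every $x=\psi(\bar x)\in E_\tau$, the point $\bar x$ is a density point of $\psi^{-1}(E_\tau)$ and a point of approximate continuity of $\Lambda_\tau\circ\psi$, and the maps $\psi$ and $\Phi_\tau\circ\psi$ have metric differentials $\|\cdot\|_0$ and $\|\cdot\|_1$ at $\bar x$. By \eqref{eq:distance}, $\|\cdot\|_1\leq\Lambda_\tau(x)\|\cdot\|_0$.

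Let $\xi$ be a limit point of $(\psi^{-1}(\Phi_\varepsilon x)-\bar x)/\varepsilon$ as $\varepsilon\to0$. Since $\Phi_\tau\Phi_\varepsilon=\Phi_\varepsilon\Phi_\tau$, we have $\|\xi\|_0=t(x)$ and $\|\xi\|_1=t(\Phi_\tau x)$. In particular,
\begin{equation}\label{eq:speed}
t(\Phi_\tau x)\leq\Lambda_\tau(x)\,t(x)\,.
\end{equation}
Let $\Jac(x)$ be the quotient of the Jacobians of $\Phi_\tau\circ\psi$ and $\psi$ at $\bar x$. It vanishes if $\|\cdot\|_1$ is degenerate. Otherwise both norms are Euclidean, since blowing up embeds them isometrically into the tangent cones at the regular points $x$ and $\Phi_\tau x$. If $t(x)>0$, Hadamard's inequality in an orthogonal basis containing $\xi$ yields
\begin{equation}\label{eq:jac}
\Jac(x)\leq\frac{t(\Phi_\tau x)}{t(x)}\,\Lambda_\tau(x)^{m-1}\,.
\end{equation}

\emph{Step 4: conclusion.} Fix $p_1\in(p_0,P(o))$. We express $\varphi$ in the variables $(u,t)$, that is, we put $\hat\varphi(u,t)\coloneqq\varphi(u,\sqrt{S-t^2}-\lambda u)$ on the set where $t\geq0$ and the second argument is at least $p_1$. By Proposition~\ref{prop:calibration}, $\hat\varphi$ is locally Lipschitz, $\hat\varphi(u,0)=0$, and $t\hat\varphi$ is nondecreasing in $t$. Since $p\geq P(o)$ on $\Sigma_0$, the function
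\[
\Theta_\tau(x)\coloneqq\Lambda_\tau(x)^m\,\hat\varphi\big(u(\Phi_\tau x),\Lambda_\tau(x)t(x)\big)\geq0
\]
is defined on all of $\Sigma_0$ if $\tau$ is small.

We have $\varphi(\Phi_\tau x)\Jac(x)\leq\Theta_\tau(x)$ for almost every $x\in E_\tau$. If $t(x)>0$, this follows from \eqref{eq:jac}, \eqref{eq:speed} and the monotonicity of $t\hat\varphi$. If $t(x)=0$, the left-hand side vanishes by \eqref{eq:speed}. By Step~1 and the area formula,
\begin{equation}\label{eq:mass}
\int_{\Sigma_0}\varphi\leq\int_{E_\tau}(\varphi\circ\Phi_\tau)\Jac\leq\int_{\Sigma_0}\Theta_\tau\,.
\end{equation}

The quotients $(\Theta_\tau-\varphi)/\tau$ are uniformly bounded. Fix $x\in\Sigma_0$. By right-continuity of $t$ along gradient curves,
\[
\Lambda_\tau(x)=1+q\tau+o(\tau)\,,\qquad u(\Phi_\tau x)=u+t^2\tau+o(\tau)\,.
\]
So the argument of $\hat\varphi$ has initial velocity $(t^2,qt)$. In this direction $h^2=S-t^2$ has derivative $2t^2(\cs r-q)=2\lambda ht^2$, and hence $p=h-\lambda u$ has derivative zero. As $\varphi$ is Lipschitz, it follows that
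\[
\lim_{\tau\to0}\frac{\Theta_\tau-\varphi}\tau=t^2\varphi'_++mq\varphi\leq-w\,.
\]
Dominated convergence in \eqref{eq:mass} completes the proof.
\end{proof}

\begin{theorem}\label{thm:linear}
If $0<\rho<\min\{\rho_*,\inr(X)\}$, then
\[
|\partial X|-A(\rho)\leq\mu(\rho)\big(|X|-V(\rho)\big)\,.
\]
The function $\mu$ from \eqref{eq:mu} is continuous and satisfies $\mu>A'/V'$.
\end{theorem}
\begin{proof}
Since $w=1-zh$, Proposition~\ref{prop:flow} and Lemma~\ref{lem:flux} give $|\Sigma|\leq\mu|X|+C\omega$. Subtract \eqref{eq:balance}. The last assertion follows from \eqref{eq:mu} and \eqref{eq:slope}.
\end{proof}

\section{The reverse isoperimetric inequality and its applications}

To apply Theorem~\ref{thm:linear} we need a lower bound for the inradius. For bodies in $\R^n$, the following estimate is due to Bezdek \cite{Bez22}. We compare $X$ radially with the lens, as is done in model spaces in \cite{DT23}, and use volume comparison in the manner of \cite{GP92}.

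\begin{proposition}\label{prop:volume}
Let $\rho=\inr(X)$, and assume $\rho<\rho_*$ if $\kappa\leq0$. Then $\operatorname{diam}X\leq2r_\rho(\pi/2)$ and $|X|\leq V(\rho)$. If $|X|=V(\rho)$, then $X$ is isometric to $L_\rho$.
\end{proposition}
\begin{proof}
Let $\delta(o)=\rho$, and let $\Ssf_o$ be the space of directions at $o$. Let $\Gamma\subseteq\Ssf_o$ be the set of directions of the shortest paths from $o$ to $\Sigma$, and put $\vartheta\coloneqq\dist(\cdot,\Gamma)$. The first variation formula gives $\dd_o\delta=-\cos\vartheta$. Since $o$ maximises $\delta$, we have $\vartheta\leq\pi/2$. For a geodesic of length $r$ in direction $\xi$, \eqref{eq:sturm} reads
\begin{equation}\label{eq:radial}
0\leq P(\exp_or\xi)\leq\psf(\rho)\cs r-\psf'(\rho)\cos\vartheta(\xi)\sn r-\lambda\md r\,.
\end{equation}
By \eqref{eq:lens}, the domain of $\exp_o$ is therefore contained in the subset $\Omega=\{r\leq r_\rho(\vartheta(\xi))\}$ of the cone of curvature $c$ over $\Ssf_o$. This bounds the diameter. By hinge comparison, $\exp_o$ is $1$-Lipschitz. It is onto, so
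\[
|X|\leq|\Omega|=\int_{\Ssf_o}v\big(r_\rho(\vartheta(\xi))\big)\,\dd\xi\,.
\]

The quotient $|\{\vartheta<\alpha\}|/\int_0^\alpha\sin^{m-1}$ is nonincreasing in $\alpha\in(0,\pi)$. For finite $\Gamma$ this is the Bishop--Gromov inequality on each of the star-shaped Voronoi cells, and the general case follows by taking increasing finite subsets with dense union. As $\vartheta\leq\pi/2$, we conclude that
\[
\frac{|\{\vartheta<\alpha\}|}{|\Ssf_o|}\geq\frac{\int_0^\alpha\sin^{m-1}}{\int_0^{\pi/2}\sin^{m-1}}\qquad\text{for }0<\alpha\leq\pi/2\,.
\]
Since $v\circ r_\rho$ is nondecreasing, $|\Omega|\leq V(\rho)\,|\Ssf_o|/\omega\leq V(\rho)$.

Suppose $|X|=V(\rho)$. Then $|\Ssf_o|=\omega$, so $\Ssf_o$ is the unit sphere. If $\rho=\Rad$, it follows that $\Omega=L_\rho$. If $\rho<\Rad$, then $r_\rho$ is strictly increasing, so the last display is an equality for almost every $\alpha$. Letting $\alpha\to0$ shows that $\Gamma$ has at most two points. As $\vartheta\leq\pi/2$, it is an antipodal pair, and again $\Omega=L_\rho$.

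The domain of $\exp_o$ has full measure in $L_\rho$. So $\exp_o$ extends to a $1$-Lipschitz map from $L_\rho$ onto $X$, which takes $\partial L_\rho$ into $\Sigma$ by \eqref{eq:radial}. It induces a $1$-Lipschitz surjection between the doubles. A $1$-Lipschitz surjection between compact $n$-dimensional Alexandrov spaces without boundary and of equal volume is an isometry \cite{Li15}. Hence $X$ is isometric to $L_\rho$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $X$ be a compact $n$-dimensional Alexandrov space with curvature $\geq c$ and nonempty $\lambda$-convex boundary. There is a unique $\rho_0$ with $|L_{\rho_0}|=|X|$, and
\[
\rho_0\leq\inr(X)\,,\qquad|\partial X|\leq|\partial L_{\rho_0}|\,.
\]
Equality in either inequality holds if and only if $X$ is isometric to $L_{\rho_0}$.
\end{theorem}
\begin{proof}
By \eqref{eq:slope}, $V$ is strictly increasing. If $\kappa>0$, Proposition~\ref{prop:volume} provides $\rho_0\leq\inr(X)$. If $\kappa\leq0$, then $V$ takes all positive values, so $\rho_0<\rho_*$ exists. In that case either $\inr(X)\geq\rho_*$, or the proposition gives $\rho_0\leq\inr(X)$.

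If $\rho_0=\inr(X)$, then $X$ is isometric to $L_{\rho_0}$ by Proposition~\ref{prop:volume}. Otherwise $\rho_0<\min\{\rho_*,\inr(X)\}$. By \eqref{eq:slope} and the continuity of $\mu$,
\begin{equation}\label{eq:gap}
A(\rho)-\mu(\rho)\big(V(\rho)-V(\rho_0)\big)<A(\rho_0)
\end{equation}
for all $\rho>\rho_0$ sufficiently close to $\rho_0$. By Theorem~\ref{thm:linear}, the left-hand side is an upper bound for $|\partial X|$.
\end{proof}

\begin{corollary}\label{cor:inradius}
If $L$ is a lens with $|\partial L|=|\partial X|$, then $|X|\geq|L|$ and $\inr(X)\geq\inr(L)$. Both inequalities are strict unless $X$ is isometric to $L$.
\end{corollary}
\begin{proof}
The functions $A$ and $V$ are strictly increasing. So Theorem~\ref{thm:main} gives $\inr(L)<\rho_0<\inr(X)$ unless $X$ is a lens.
\end{proof}

\begin{corollary}\label{cor:power}
If $c=0$ and $\lambda=1$, then $|X|/|\Bsf^n|\geq(|\partial X|/\omega)^{(n+1)/(n-1)}$, with equality only for $\Bsf^n$. This fails for every smaller exponent.
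\end{corollary}
\begin{proof}
The lens bounded by two caps of angular radius $\theta\in(0,\pi/2]$ has
\[
A=2m|\Bsf^m|\int_0^\theta\sin^{m-1}\,,\qquad V=2|\Bsf^m|\int_0^\theta\sin^{m+1}\,.
\]
Thus $A^{-2/m}\,\dd V/\dd A$ is a constant multiple of $\big(\sin^m\theta/\int_0^\theta\sin^{m-1}\big)^{2/m}$. The quotient in brackets is $m$ times a weighted mean of the cosine over $[0,\theta]$, so it decreases strictly in $\theta$. Therefore $V/A^{1+2/m}$ decreases strictly as well, and is smallest for the ball. Now apply Theorem~\ref{thm:main}. As $\theta\to0$, the ratio $V/A^{1+2/m}$ stays bounded, which rules out smaller exponents.
\end{proof}

\begin{corollary}\label{cor:stability}
Let $L$ be a lens, and let $X_i$ be spaces as in Theorem~\ref{thm:main} with $|X_i|\to|L|$ and $|\partial X_i|\to|\partial L|$. Then $X_i\to L$ in the Gromov--Hausdorff sense, and $X_i$ is homeomorphic to a closed ball for large $i$.
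\end{corollary}
\begin{proof}
Write $L=L_{\rho_0}$. Proposition~\ref{prop:volume} gives $\liminf\inr(X_i)\geq\rho_0$. If $\limsup\inr(X_i)>\rho_0$, then $\rho_0<\rho_*$, and Theorem~\ref{thm:linear} with \eqref{eq:gap} contradicts $|\partial X_i|\to A(\rho_0)$. So $\inr(X_i)\to\rho_0$, and the diameters are bounded by Proposition~\ref{prop:volume}.

By compactness and volume convergence \cite{BuGP92}, each subsequence subconverges to an $n$-dimensional Alexandrov space $X$ of curvature $\geq c$ with $|X|=|L|$. By Perelman's stability theorem \cite{Per91,Kap07}, the convergence is realised by homeomorphisms. These preserve boundaries, so the functions $\delta$ and $P$ converge uniformly. Every interior segment of a geodesic of $X$ is the unique geodesic between its ends, hence a limit of geodesics. Thus \eqref{eq:concave} passes to the limit, and $X$ is $\lambda$-convex with inradius $\rho_0$. By Proposition~\ref{prop:volume}, $X$ is isometric to $L$.
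\end{proof}

\end{document}
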